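\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\fB}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Span}{span}

\begin{document}
\title[Measure rigidity for translation actions]{Measure rigidity for translation actions on simple Lie groups and applications}
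\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a group of algebraic elements of a connected simple Lie group $G$ with trivial center. Consider any subrelation of the orbit relation of the left translation action $\Gamma\curvearrowright G$, together with any ergodic quasi-invariant measure. We prove that either the subrelation is hyperfinite, or the measure charges a coset of a proper algebraic subgroup, or the measure is absolutely continuous and the subrelation is strongly ergodic. The local spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy corresponds to the whole relation and the Haar measure. We give applications to solid ergodicity, Furstenberg measures and orbit equivalence rigidity. In particular, the group of algebraic rotations acts amenably on the $2$-sphere with respect to every singular quasi-invariant measure.
\end{abstract}
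\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $G$ be a connected simple Lie group with Haar measure $m$. Boutonnet, Ioana and Salehi Golsefidy \cite{BISG17} proved that a dense subgroup $\Gamma<G$ of algebraic elements acts on $(G,m)$ with local spectral gap or, equivalently, strongly ergodically. The compact case is due to Bourgain and Gamburd \cite{BG08,BG12} and to Benoist and de Saxc\'e \cite{BdS16}. Local spectral gap has since been established for groups of Euclidean isometries \cite{BI20}. It has been applied to equidecompositions \cite{GMP22} and to the Stuck--Zimmer conjecture \cite{MY26}.

These gap theorems concern one equivalence relation, the whole orbit relation
\[R_\Gamma=\{(x,\gamma x)\mid x\in G,\ \gamma\in\Gamma\},\]
and one measure, the Haar measure. Our goal is to remove both restrictions. We use the following standard notions.

\begin{definition}
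Let $S$ be a countable Borel equivalence relation and $\nu$ a Borel probability measure on the underlying space. The measure $\nu$ is {\it quasi-invariant} if the $S$-saturation of every null set is null. It is {\it ergodic} if every invariant Borel set is null or conull.

The relation $S$ is {\it hyperfinite} if, off a null set, it is an increasing union of Borel equivalence relations with finite classes. By \cite{CFW81}, this is the same as amenability.

A sequence of Borel sets $A_j$ is {\it almost invariant} if $\one_{A_j}\circ\phi-\one_{A_j}\to0$ in measure on the domain of $\phi$, for every partial Borel injection $\phi$ with graph in $S$. The relation is {\it strongly ergodic} if every such sequence satisfies $\nu(A_j)(1-\nu(A_j))\to0$.
\end{definition}

Two questions motivate this work. The first is whether the gap survives in subrelations. Chifan and Ioana \cite{CI10} showed that every subrelation of a Bernoulli action splits into a hyperfinite part and countably many strongly ergodic parts. This property, {\it solid ergodicity}, also holds for $\mathrm{SL}_2(\mathbb Z)\curvearrowright\mathbb T^2$ \cite{Oz09} and for many Gaussian actions \cite{Bt12}. We are not aware of an earlier result of this kind for translation actions on simple Lie groups. The difficulty is that a subrelation uses different group elements at different points, in a merely measurable way.

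The second question is which measures on $G$ make the action non-amenable. If $\Gamma$ is dense, the Haar measure does \cite{BrG07}, and so do the Haar measures of suitable subgroups. One may ask whether a fractal measure can.

\subsection{Measure rigidity}
Let $\mathfrak g$ be the Lie algebra of $G$. We call $\Gamma<G$ a {\it group of algebraic elements} if, in some basis of $\mathfrak g$, all matrices $\Ad(\gamma)$, $\gamma\in\Gamma$, have algebraic entries. Such a group is countable. An {\it algebraic subgroup} of $G$ is a subgroup defined by polynomial equations in the entries of $\Ad$. One theorem addresses both questions.

\begin{main}[measure rigidity]\label{main}
Let $G$ be a connected simple Lie group with trivial center and $\Gamma<G$ a group of algebraic elements. Let $S\subset R_\Gamma$ be a Borel subequivalence relation and $\nu$ an ergodic $S$-quasi-invariant probability measure on $G$.

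Then at least one of the following holds:
\begin{enumerate}
\item $S$ is hyperfinite with respect to $\nu$.
\item $\nu(Lg)>0$ for some proper algebraic subgroup $L<G$ and some $g\in G$.
\item $\nu$ is absolutely continuous with respect to $m$, and $S$ is strongly ergodic.
\end{enumerate}
\end{main}

No invariance, dimension or entropy condition is imposed on $\nu$. Theorem \ref{general} gives a version without ergodicity.

\begin{remark}
Take $\Gamma$ dense, $S=R_\Gamma$ and $\nu$ equivalent to $m$. Then (1) fails by \cite{BrG07} and (2) clearly fails, so the action is strongly ergodic. By \cite[Theorem 7.1]{BISG17}, this is the main theorem of that paper for center-free groups. We do not obtain an independent proof of it, since we use \cite[Theorem 6.7]{BISG17}.
\end{remark}

\begin{remark}
Alternative (2) is needed, as the Haar measure of $\SO(3)<\SO(5)$ shows, and we do not analyze it further. Nor do we remove the algebraicity assumption. Doing so would prove the spectral gap conjecture, which remains open even for almost every pair in $\mathrm{SU}(2)$ (see \cite{PS26}).
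\end{remark}

\subsection{Applications}
In what follows, $\Gamma<G$ are as in Theorem \ref{main}.

\subsubsection{\bf Solid ergodicity}
The hypothesis of the next statement is automatic for $G=\SO(3)$ and $G=\PSL_2(\R)$, whose proper algebraic subgroups are virtually solvable.

\begin{mcor}\label{solid}
Assume that $\Gamma\cap L$ is amenable for every proper algebraic subgroup $L<G$. Let $S\subset R_\Gamma$ be a Borel subrelation and $\nu$ an $S$-quasi-invariant probability measure.

Then $G$ has a countable partition into $S$-invariant Borel sets $Z_0,Z_1,\dots$ such that $S$ is hyperfinite on $Z_0$, while on each $Z_i$, $i\geqslant1$, the measure $\nu$ is absolutely continuous and $S$ is strongly ergodic.
\end{mcor}

Thus these translation actions are solidly ergodic, and they are hyperfinite with respect to every singular quasi-invariant measure.

\subsubsection{\bf Homogeneous spaces and Furstenberg measures}
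Theorem \ref{main} descends to quotients by amenable subgroups. Amenability of actions is meant in the sense of Zimmer \cite{Zi78}.

\begin{mcor}\label{homog}
Let $H<G$ be a closed amenable subgroup and $\nu$ an ergodic $\Gamma$-quasi-invariant probability measure on $G/H$.

Then $\Gamma\curvearrowright(G/H,\nu)$ is amenable, or $\nu$ is absolutely continuous, or there is an equivariant measurable map $G/H\to\Gamma/(\Gamma\cap L)$ for some proper algebraic subgroup $L<G$.

If $G$ is $\SO(3)$ or $\PSL_2(\R)$, then the action is amenable for every singular quasi-invariant $\nu$, ergodic or not.
\end{mcor}

Now let $G$ be non-compact with minimal parabolic subgroup $P$, and let $\Gamma$ be Zariski dense. Let $\mu$ be a probability measure whose support generates $\Gamma$. Then $G/P$ carries a unique $\mu$-stationary measure $\nu$, the {\it Furstenberg measure}. It is a {\it $\mu$-boundary}: if $g_1,g_2,\dots$ are independent with law $\mu$, then $g_1\cdots g_n\nu$ converges almost surely to a Dirac mass \cite[Chapter 10]{BQ16}. Put $\hat\nu=\sum_\gamma c_\gamma\,\gamma\nu$, where the $c_\gamma>0$ have sum $1$.

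Absolute continuity of $\nu$ has been proved for special classes of finitely supported $\mu$ in \cite{Bo12,BQ18,Ki23}. For $\PSL_2(\R)$, its dimension was computed in \cite{HS17}. The following criterion needs no assumption on the moments or the entropy of $\mu$.

\begin{mcor}\label{furst}
Either the Furstenberg measure $\nu$ is absolutely continuous, or the action $\Gamma\curvearrowright(G/P,\hat\nu)$ is amenable. If $\Gamma$ is dense, these two cases exclude each other.

In the second case, every compact metrizable $\mu$-boundary which has a unique stationary measure is an equivariant quotient of $(G/P,\nu)$.
\end{mcor}

For example, let $\mu$ be supported on $\mathrm{SL}_2(\mathbb Q)$, and let $p$ be a prime at which $\Gamma$ is unbounded. If $\nu$ is singular, then the limit of the random walk in $\mathbb P^1(\mathbb Q_p)$ is a function of its limit in $\mathbb P^1(\R)$.

\subsubsection{\bf Orbit equivalence rigidity}
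Ioana \cite{Io17} proved that strongly ergodic translation actions are determined by their orbit relations. Combining his argument with Theorem \ref{main} gives rigidity for arbitrarily sparse subrelations.

\begin{mcor}\label{oe}
Let $(S,\nu)$ be as in Theorem \ref{main}, and assume that (1) and (2) fail. Let $\Lambda<G$ be any countable subgroup. Let $\theta$ be an injective Borel map from a conull set to $G$ which sends $S$ into $R_\Lambda$.

Then there are an automorphism $\alpha$ of $G$ and $b\in G$ such that $\theta(x)=\alpha(x)b$ on a set of positive measure. Moreover, $\Gamma\cap\alpha^{-1}(\Lambda)$ is dense in $G$.
\end{mcor}

For instance, let $p\neq q$ be odd primes. A dense subgroup of $\SO(3)$ cannot have all its traces in $\mathbb Z[1/p]\cap\mathbb Z[1/q]=\mathbb Z$. So, by Corollaries \ref{solid} and \ref{oe}, the orbit relations of $\SO(3,\mathbb Z[1/p])$ and $\SO(3,\mathbb Z[1/q])$ have no common non-hyperfinite subrelation, whatever the measure.

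\subsection{On the proof of measure rigidity}
Assume that (1) and (2) fail. We run a reversible Markov chain $x_n=\gamma_nx_0$ inside the classes of $S$. The increments of $\gamma_n$ are not independent. Nevertheless, the law of $\gamma_n$ at a single large time $n$ can be treated as an ordinary convolution kernel.

{\bf Escaping subgroups.} We select the smallest subgroups that witness the non-amenability of $S$, and move them around by $S$. This produces a chain for which a fixed proportion of the law of $\gamma_n$ gives exponentially small mass to all proper algebraic subgroups.

{\bf Restricted spectral gap.} By the estimate of \cite{BISG17}, convolution by that part of the law has norm at most $e^{-cn}$ on highly oscillating functions.

{\bf Overlaps.} The action is isometric, so $\gamma_n$ carries only $o(n)$ bits of information about $x_0$. As a result, $\nu$ and $\gamma_n\nu$ typically share a mass $e^{-o(n)}$. If $\nu$ were singular, or $S$ not strongly ergodic, this would give highly oscillating functions which violate the previous bound.

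\subsection{Organization of the paper}
Section 2 contains preliminaries and the general form of Theorem \ref{main}. Sections 3, 4 and 5 carry out the three steps above. Section 6 proves the corollaries.

\section{Preliminaries}

\subsection{Terminology}
We identify $G$ with $\Ad(G)\subset\mathrm{GL}_d(\R)$, where $d=\dim G$, using a basis in which $\Gamma$ has algebraic entries. Let $\|\cdot\|$ be the Hilbert--Schmidt norm on matrices. For $H\subset G$, let $H^{(\delta)}$ be the set of elements of $G$ within distance $\delta$ of $H$, and put $B_\varepsilon(1)=\{1\}^{(\varepsilon)}$. A subset of $G$ is {\it bounded} if it has compact closure. The letter $C$ denotes constants which may change from line to line.

For a $\Gamma$-set $Y$, we denote by $\lambda_Y$ the permutation representation on $\ell^2(Y)$. We write $\check\mu$ for the image of a measure $\mu$ under inversion.

For a subrelation $T\subset R_\Gamma$ and $\gamma\in\Gamma$, put $T_\gamma=\{x\mid(x,\gamma x)\in T\}$. Until the end of Section 5, we fix a Borel subrelation $S\subset R_\Gamma$ and an $S$-quasi-invariant probability measure $\nu$, not necessarily ergodic. Define
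\[\sigma_\gamma=\one_{S_\gamma}\,(\nu\wedge\gamma^{-1}_*\nu),\]
where $\wedge$ denotes the largest measure below two given ones. Then
\begin{equation}\label{sigma}
\sigma_\gamma\leqslant\nu,\qquad\gamma_*\sigma_\gamma=\sigma_{\gamma^{-1}},\qquad\sigma_\gamma\text{ is equivalent to }\one_{S_\gamma}\nu.
\end{equation}

We use the following standard facts \cite{CFW81,KM04}. Hyperfiniteness passes to subrelations and to restrictions. A relation is hyperfinite if the space is covered by countably many sets on which it is hyperfinite. Actions of amenable groups are hyperfinite. A free action is amenable if and only if it is hyperfinite.

\subsection{Subalgebras}
It is convenient to work with linear spans in place of Zariski closures. Let $\cA=\Span_\R(G)\subset M_d(\R)$, and let $\fB$ be the set of algebras $\Span_\R(\Delta)$, where $\Delta$ is a subgroup of $\Gamma$. The set $\fB$ is countable and invariant under conjugation by $\Gamma$. The algebra generated by any family of members of $\fB$ belongs to $\fB$.

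We call $B\in\fB$ {\it proper} if $B\neq\cA$. We put
\[\Gamma_B=\Gamma\cap B,\qquad S^B=S\cap R_{\Gamma_B},\qquad L_B=\{g\in G\mid gBg^{-1}=B\}.\]
Note that $\Gamma_B$ is a subgroup, and that $\Gamma_{\R1}$ is trivial.

If $B\neq\R1,\cA$, then $L_B$ is a proper algebraic subgroup. Indeed, if $L_B=G$, then $G\cap B$ is a non-trivial closed normal subgroup of $G$, so $G\subset B$.

\subsection{Deduction of Theorem \ref{main} from a decomposition theorem}
For $B\in\fB$, choose a Borel set $D_B$ such that $S^B$ is hyperfinite on $G\setminus D_B$, but on no subset of $D_B$ of positive measure. It is unique up to null sets, and we take $D_{\R1}=\emptyset$. Put
\[M_B=D_B\setminus\bigcup_{B'\in\fB,\ B'\subsetneq B}D_{B'}.\]
For $x\in G$, let $N(x)\in\fB$ be the unital algebra generated by
\[\{\gamma^{-1}B\gamma\mid\gamma\in\Gamma,\ B\in\fB,\ x\in S_\gamma,\ \gamma x\in M_B\}.\]
The map $N$ plays the role of an algebraic hull, in Zimmer's sense, for the non-amenable part of $S$. It is Borel, and
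\begin{equation}\label{equiv}
N(\gamma x)=\gamma N(x)\gamma^{-1}\qquad\text{for all }x\in S_\gamma.
\end{equation}
Hence the sets $\Omega_0=\{N=\R1\}$, $\Omega_2=\{N=\cA\}$ and $\Omega_1=G\setminus(\Omega_0\cup\Omega_2)$ are $S$-invariant.

\begin{theorem}\label{general}
The following hold.
\begin{enumerate}
\item $S$ is hyperfinite on $\Omega_0$.
\item For each $B\in\fB$, the restriction of $S$ to $\{N=B\}$ is contained in $R_{\Gamma\cap L_B}$.
\item $\nu$ is absolutely continuous on $\Omega_2$. Up to a null set, $\Omega_2$ is a countable disjoint union of invariant sets on which $S$ is strongly ergodic.
\end{enumerate}
\end{theorem}

The first two assertions are immediate. Indeed, a point of $D_B$ lies in $M_{B'}$ for some $B'\subset B$ with $B'\neq\R1$, so it is not in $\Omega_0$. Taking $B=\Span(\Gamma)$ gives (1), and \eqref{equiv} gives (2). Assertion (3) is proved in Section 5.

{\bf Proof of Theorem \ref{main}.}
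One of the sets $\Omega_i$ is conull, and only the case $i=1$ needs an argument. By \eqref{equiv}, the map $x\mapsto x^{-1}N(x)x$ is $S$-invariant, hence constant almost everywhere. Choose $B\neq\R1,\cA$ such that $\{N=B\}$ has positive measure. Almost any two points $x,x'$ of this set satisfy $x^{-1}Bx=x'^{-1}Bx'$, that is, $x'\in L_Bx$. So $\nu$ charges a coset of $L_B$.
\hfill$\blacksquare$

\section{Escape from subgroups}

\subsection{A Poincar\'e inequality}
The next lemma adapts the isoperimetric characterization of amenability \cite{CFW81,Ka97}. What matters for us is that the constant does not depend on $Y$.

\begin{lemma}\label{poincare}
Let $\Delta<\Gamma$, let $T\subset S\cap R_\Delta$ be a Borel subrelation, and let $X$ be a Borel set on which $T$ is not hyperfinite. Then there are a bounded set $X'\subset X$ of positive measure, a finite symmetric set $F\subset\Delta$ and $C>0$ with the following property.

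Let $Y$ be a countable $\Delta$-set such that $T\cap R_{\Stab(y)}$ is hyperfinite on $X'$ for every $y\in Y$. Then every $\xi\in L^2(X'\times Y)$ satisfies
\[\int_{X'}\sum_y|\xi(x,y)|^2\,d\nu\leqslant C\sum_{s\in F}\int_{T_s\cap X'\cap s^{-1}X'}\sum_y|\xi(sx,sy)-\xi(x,y)|^2\,d\sigma_s.\]
\end{lemma}

{\it Proof.}
A {\it tile} in $X'$ is a pair $(Q,V)$, where $Q\subset\Delta$ is finite and contains $1$, the Borel set $V$ lies in $\bigcap_{q\in Q}T_q$, and the sets $qV$, $q\in Q$, are disjoint subsets of $X'$. Its boundary is
\[b_{X',F}(Q,V)=\sum_{s\in F}\ \sum_{q\in Q,\ sq\notin Q}\sigma_s(qV\cap T_s\cap s^{-1}X').\]

{\bf Claim.} There are $X'$, $F$ and $\varepsilon>0$ such that $b_{X',F}(Q,V)\geqslant\varepsilon\,\nu(QV)$ for every tile in $X'$.

{\it Proof of the claim.}
Assume not. Let $F_k$ be finite symmetric sets increasing to $\Delta$, and let $X_k$ be bounded sets increasing to $X$. Fix $k$. Remove tiles from $X_k$ one after another, each having $F_k$-boundary less than $2^{-k}\nu(QV)$ relative to the set that remains just before its removal. Each tile has positive measure, so after a countable ordinal number of steps only a null set is left.

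The sets $Qv$, $v\in V$, are the classes of a finite subrelation $T^k\subset T$. Consider an edge $(x,sx)\in T\setminus T^k$ inside $X_k$, with $s\in F_k$. It is counted in the boundary of the first tile that contains one of its endpoints. By \eqref{sigma},
\[\sum_{s\in F_k}\sigma_s\{x\in T_s\cap X_k\cap s^{-1}X_k\mid(x,sx)\notin T^k\}\leqslant2^{1-k}.\]
By the Borel--Cantelli lemma, $T$ agrees on $X$ with $\bigcup_k\bigcap_{l\geqslant k}T^l$, off a null set. So $T$ is hyperfinite on $X$, a contradiction.
\hfill$\square$

Let $\tilde T$ be the relation on $X'\times Y$ formed by the pairs $((x,y),(\gamma x,\gamma y))$ with $x\in T_\gamma$. Its restriction to $X'\times\{y\}$ is a copy of $T\cap R_{\Stab(y)}$, so $\tilde T$ is hyperfinite. We call the pairs with $\gamma=s\in F$ {\it edges}, and we measure them by $\sigma_s$ times counting measure.

Let $W\subset X'\times Y$ have finite measure $|W|$, and let $\tilde T^k$ be finite relations increasing to $\tilde T|_W$. For each $k$, the set $W$ splits into countably many pieces $\{(qv,qy)\mid q\in Q,\ v\in V\}$, where $y\in Y$ and $(Q,V)$ is a tile, on which the $\tilde T^k$-classes are given by fixing $v$. To see this, choose a Borel transversal, sort its points by $y$ and $Q$, and cut the resulting sets $V$ into small enough parts.

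By the claim, the edges that start in $W$ and are not in $\tilde T^k$ have measure at least $\varepsilon|W|$. Letting $k\to\infty$, we find that the edges leaving $W$ have measure at least $\varepsilon|W|$.

Apply this to $W=\{|\xi|^2>t\}$ and integrate over $t>0$. If $D$ denotes the sum on the right side of the asserted inequality, then the Cauchy--Schwarz inequality and \eqref{sigma} give
\[\varepsilon\|\xi\|_2^2\leqslant\int_{\text{edges }(z,z')}|\xi(z)-\xi(z')|\,\big(|\xi(z)|+|\xi(z')|\big)\leqslant2|F|^{1/2}\|\xi\|_2\,D^{1/2}.\]
\hfill$\blacksquare$

\subsection{A reversible random walk}\label{walk}
Let $X$ be a bounded set of positive measure, and let $F\subset\Gamma$ be a finite symmetric set containing $1$. Let $\nu_X$ be the normalized restriction of $\nu$ to $X$, and put
\[\tau_\gamma=\one_{S_\gamma}(\nu_X\wedge\gamma^{-1}_*\nu_X)=\nu(X)^{-1}\one_{X\cap\gamma^{-1}X}\,\sigma_\gamma.\]
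For $s\in F\setminus\{1\}$ let $p(x,s)=\frac1{2|F|}\frac{d\tau_s}{d\nu_X}(x)$, and let $p(x,1)=1-\sum_{s\neq1}p(x,s)\geqslant\frac12$.

The {\it $(X,F)$-walk} starts at a point $x_0$ of law $\nu_X$. It moves by $x_i=s_ix_{i-1}$, where $s_i$ is chosen with probability $p(x_{i-1},s_i)$. It stays in $X$ and in one $S$-class, and by \eqref{sigma} it is stationary and reversible. We write
\[\gamma_n=s_n\cdots s_1,\qquad p_n(x,\gamma)=\Pb(\gamma_n=\gamma\mid x_0=x),\qquad\pi_n(\gamma)=\Pb(\gamma_n=\gamma).\]
The measure $\pi_n$ is symmetric and is supported on $F^n\cap XX^{-1}$.

\begin{proposition}[escape from subgroups]\label{escape}
Let $Z\subset\Omega_2$ be an $S$-invariant set of positive measure. Then there are $X\subset Z$ and $F$ as above, and constants $\beta,\kappa>0$, with the following property. For every $n$ there is a positive measure $\mu_n\leqslant\pi_n$ of mass at least $\beta$ such that
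\[\|\lambda_{\Gamma/\Gamma_B}(\mu_n)\|\leqslant e^{-\kappa n}\qquad\text{for every proper }B\in\fB.\]
\end{proposition}

{\it Proof.}
{\bf Step 1: construction of the walk.}
We have $N=\cA$ on $Z$, and $\Gamma\times\fB$ is countable. So we can find $g_1,\dots,g_r\in\Gamma$, $B_1,\dots,B_r\in\fB$ and a bounded set $E_0\subset Z$ of positive measure such that
\begin{itemize}
\item the algebras $g_i^{-1}B_ig_i$ generate $\cA$;
\item $E_0\subset S_{g_i}$ and $g_iE_0\subset M_{B_i}$ for every $i$;
\item $\nu\leqslant C\sigma_{g_i}$ on $E_0$ for every $i$.
\end{itemize}
For $i=1,\dots,r$ in turn, apply Lemma \ref{poincare} to $\Delta=\Gamma_{B_i}$, $T=S^{B_i}$ and the set $g_iE_{i-1}\subset D_{B_i}$. This gives $X_i\subset g_iE_{i-1}$ and $F_i$, and we put $E_i=g_i^{-1}X_i$.

Let $E=E_r$ and $X=E\cup X_1\cup\dots\cup X_r$. Let $F$ contain $1$, the sets $F_i$ and the elements $g_i^{\pm1}$. Note that $g_iE\subset X_i$ for every $i$.

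{\bf Step 2: a lower bound on the Dirichlet form.}
Fix a proper $B\in\fB$ and put $Y=\Gamma/\Gamma_B$. On $L^2(X\times Y)$, with respect to $\nu_X$ times counting measure, define
\[\mathsf P\xi(x,y)=\sum_sp(x,s)\,\xi(sx,sy).\]
This is a self-adjoint contraction, and $\mathsf P\geqslant0$ because $p(x,1)\geqslant\frac12$. Its Dirichlet form is
\[\cE(\xi)=\langle(1-\mathsf P)\xi,\xi\rangle=\frac1{4|F|}\sum_{s\in F}\int\sum_y|\xi(sx,sy)-\xi(x,y)|^2\,d\tau_s(x).\]
We claim that there is $c\in(0,1)$, independent of $B$, such that
\begin{equation}\label{hardy}
\cE(\xi)\geqslant c\,\|\one_{E\times Y}\,\xi\|_2^2\qquad\text{for all }\xi.
\end{equation}

For $y=g\Gamma_B$ put $B_y=gBg^{-1}$, so that $\Stab(y)=\Gamma\cap B_y$. The set $Y_i=\{y\mid B_i\not\subset B_y\}$ is invariant under $\Gamma_{B_i}$. If $y\in Y_i$, then $B'=\Span(\Gamma\cap B_i\cap B_y)$ is strictly contained in $B_i$, and $S^{B_i}\cap R_{\Stab(y)}\subset S^{B'}$. This relation is hyperfinite on $X_i$, because $X_i\subset M_{B_i}$. So Lemma \ref{poincare} gives
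\[\|\one_{X_i\times Y_i}\,\xi\|_2^2\leqslant C\,\cE(\xi).\]

For every $y\in Y$ there is $i$ with $g_iy\in Y_i$. Otherwise $B_y$ would contain all the algebras $g_i^{-1}B_ig_i$, and would equal $\cA$. Therefore, for $x\in E$,
\[|\xi(x,y)|^2\leqslant2\sum_i\Big(|(\one_{X_i\times Y_i}\xi)(g_ix,g_iy)|^2+|\xi(g_ix,g_iy)-\xi(x,y)|^2\Big).\]
Sum over $y$ and integrate over $E$, using $\nu\leqslant C\sigma_{g_i}$ on $E$ and $(g_i)_*\sigma_{g_i}\leqslant\nu$. This proves \eqref{hardy}.

{\bf Step 3: counting visits to $E$.}
Let $w=(1-c\one_E)^{-1/2}$, viewed as a multiplication operator. By \eqref{hardy} we have $0\leqslant w\mathsf Pw\leqslant1$.

Let $V_n$ be the number of $i\in\{0,\dots,n\}$ with $x_i\in E$, and put $\beta=\nu_X(E)/2$. Define
\[\mu_n(\gamma)=\Pb\big(\gamma_n=\gamma,\ V_n\geqslant\beta(n+1)\big).\]
Since $V_n\leqslant n+1$ and $\E V_n=2\beta(n+1)$, the mass of $\mu_n$ is at least $\beta$. For non-negative unit vectors $u,v\in\ell^2(Y)$ we have, using $w\geqslant1$,
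\begin{align*}
1\geqslant\langle(w\mathsf Pw)^n(1\otimes u),1\otimes v\rangle&\geqslant\E\Big[\prod_{i=0}^nw(x_i)\sum_yu(\gamma_ny)v(y)\Big]\\
&\geqslant(1-c)^{-\beta n/2}\,\langle u,\lambda_Y(\mu_n)v\rangle.
\end{align*}
Hence $\|\lambda_Y(\mu_n)\|\leqslant(1-c)^{\beta n/2}$.
\hfill$\blacksquare$

\section{Restricted spectral gap for long words}

The following theorem is our one deep input. Its proof combines de Saxc\'e's product theorem with the Bourgain--Gamburd method.

\begin{theorem}[{\cite[Theorem 6.7]{BISG17}}]\label{bisg}
Let $K\subset G$ be compact and let $d_1,d_2>0$. Then there are $c_1,\varepsilon_0>0$ such that the following holds. Let $0<\varepsilon<\varepsilon_0$, and let $\rho$ be a symmetric probability measure supported on $B_\varepsilon(1)$. Assume that for all small enough $\delta>0$ and all proper closed connected subgroups $H<G$,
\[\rho^{*2k}(H^{(\delta)})\leqslant\delta^{d_1},\qquad\text{where }k=\Big\lfloor d_2\frac{\log(1/\delta)}{\log(1/\varepsilon)}\Big\rfloor.\]

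Then there is a finite dimensional subspace $V\subset L^2(K)$ such that $\|\rho*f\|_2\leqslant\varepsilon^{c_1}\|f\|_2$ for all $f\in L^2(K)\ominus V$.
\end{theorem}

To verify its hypothesis we use a variant of \cite[Proposition 3.9]{BISG17}. This is the only place where algebraicity is used in an essential way. Fix a finite symmetric set $F\subset\Gamma$ containing $1$.

\begin{lemma}\label{dioph}
There is $C_0>0$ such that for every $\ell\geqslant1$ and every proper closed connected subgroup $H<G$, the set $F^\ell\cap H^{(e^{-C_0\ell})}$ is contained in $\Gamma_B$ for some proper $B\in\fB$.
\end{lemma}

{\it Proof.}
Let $\mathfrak h$ be the Lie algebra of $H$, or any line if $H$ is trivial. Let $\Pi$ be the orthogonal projection onto $\mathfrak h$, and put $\Phi(a)=\|(1-\Pi)a\Pi\|$ for $a\in\cA$. This seminorm vanishes on $H$, and
\[\Phi(aa')\leqslant\|a\|\Phi(a')+\Phi(a)\|a'\|.\]
The adjoint representation is irreducible and Grassmannians are compact. So there is $c_0>0$, independent of $H$, such that $\Phi(a)\geqslant c_0$ for some $a\in\cA$ of norm $1$.

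Let $\Sigma=F^\ell\cap H^{(\delta)}$, and let $B\in\fB$ be the span of the group generated by $\Sigma$. It is spanned by the products of at most $d^2$ elements of $\Sigma$. Suppose that $B=\cA$, and choose a basis $(a_i)$ of $\cA$ among these products. Then $\|a_i\|\leqslant e^{C\ell}$ and $\Phi(a_i)\leqslant e^{C\ell}\delta$, where $C$ depends only on $F$.

The Gram determinant of $(a_i)$ is a non-zero element of a fixed number field. Its denominator and all its conjugates are at most $e^{C\ell}$, so its absolute value is at least $e^{-C\ell}$. By Cramer's rule, the coordinates of any $a\in\cA$ of norm $1$ in this basis are at most $e^{C\ell}$. Thus $c_0\leqslant e^{C\ell}\delta$. This is false for $\delta=e^{-C_0\ell}$ if $C_0$ is large.
\hfill$\blacksquare$

\begin{proposition}[restricted spectral gap]\label{gap}
Let $K\subset G$ be compact and $\kappa>0$. Then there is $c>0$ such that the following holds for all large $n$. Let $\mu$ be a positive measure on $F^n\cap K$, of mass at most $1$, such that $\|\lambda_{\Gamma/\Gamma_B}(\mu)\|\leqslant e^{-\kappa n}$ for every proper $B\in\fB$.

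Then every weakly null sequence of unit vectors $f_j\in L^2(K)$ satisfies
\[\limsup_j\|\mu*f_j\|_2\leqslant e^{-cn}.\]
\end{proposition}

{\it Proof.}
Put $a=\kappa/(4d)$ and $\varepsilon=e^{-an}$. Partition $K$ into at most $C\varepsilon^{-d}$ sets $K_i$ with $K_i^{-1}K_i\subset B_\varepsilon(1)$. Let $\mu_i$ be the restriction of $\mu$ to $K_i$, and let $t_i$ be its mass. The pieces with $t_i<e^{-\kappa n/2}$ have total mass at most $Ce^{-\kappa n/4}$.

Suppose that $t_i\geqslant e^{-\kappa n/2}$. Then $\rho=t_i^{-2}\,\check\mu_i*\mu_i$ is a symmetric probability measure on $F^{2n}\cap B_\varepsilon(1)$. Since $0\leqslant\mu_i\leqslant\mu$, we have $\|\lambda_{\Gamma/\Gamma_B}(\rho)\|\leqslant e^{-\kappa n}$. Hence $\rho^{*2k}(\Gamma_B)\leqslant e^{-2\kappa nk}$ for all $k$ and all proper $B$.

Take $d_1=\kappa/(4C_0)$ and $d_2=a/(4C_0)$, which do not depend on $n$. In Theorem \ref{bisg} we then have $k=\lfloor\log(1/\delta)/(4C_0n)\rfloor$, so $\delta\leqslant e^{-4C_0nk}$. Lemma \ref{dioph}, with $\ell=4nk$, gives for small $\delta$
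\[\rho^{*2k}(H^{(\delta)})\leqslant e^{-2\kappa nk}\leqslant\delta^{d_1}.\]
For large $n$, Theorem \ref{bisg} therefore yields $\limsup_j\|\rho*f_j\|_2\leqslant\varepsilon^{c_1}$.

Finally, $\|\mu_i*f_j\|_2^2=t_i^2\langle\rho*f_j,f_j\rangle$. Summing over $i$, we obtain
\[\limsup_j\|\mu*f_j\|_2\leqslant e^{-ac_1n/2}+Ce^{-\kappa n/4}.\]
\hfill$\blacksquare$

\section{Overlaps and the proof of Theorem \ref{general}}

\subsection{The information carried by the walk}
Consider any $(X,F)$-walk, with the notation of Section \ref{walk}. Let $\omega(\gamma)$ be the total mass of $\tau_\gamma$. This is the mass shared by $\nu_X$ and $\gamma^{-1}_*\nu_X$ along $S$.

\begin{lemma}\label{info}
For every $\eta>0$, we have $\Pb\big(p_n(x_0,\gamma_n)>e^{\eta n}\pi_n(\gamma_n)\big)\to0$.
\end{lemma}

{\it Proof.}
Let $J_n=\log\big(p_n(x_0,\gamma_n)/\pi_n(\gamma_n)\big)$. Its expectation is the mutual information $I(x_0;\gamma_n)$. Its negative part has expectation at most $\E e^{-J_n}\leqslant1$. By Markov's inequality, it suffices to show that $I(x_0;\gamma_n)=o(n)$.

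Let $\mathsf H$ denote Shannon entropy, put $h=\mathsf H(s_1\mid x_0)$, and fix $a>0$. There is a continuous function $q:G\times F\to(0,1]$ with $\sum_sq(x,s)=1$ such that
\[\E[-\log q(x_0,s_1)]\leqslant h+a.\]
Indeed, approximate $p$ in $L^1(\nu_X)$ by continuous probability vectors, and mix the result with a small multiple of the uniform vector.

Fix a left-invariant Riemannian metric on $G$. Choose $r>0$ such that $|\log q(z,s)-\log q(x,s)|\leqslant a$ whenever $x\in X$ and $z$ is within distance $r$ of $x$. Partition $X$ into $M$ cells of diameter at most $r$, and mark one point in each cell. Let $z_0$ be the marked point of the cell of $x_0$, and put $z_i=\gamma_iz_0$.

Left translations are isometries, so $z_i$ stays within distance $r$ of $x_i$ for all $i$. Moreover, $z_{i-1}$ is a function of $z_0,s_1,\dots,s_{i-1}$. By Gibbs' inequality and stationarity,
\[\mathsf H(s_i\mid z_0,s_1,\dots,s_{i-1})\leqslant\E[-\log q(z_{i-1},s_i)]\leqslant h+2a.\]
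The Markov property gives $\mathsf H(z_0,s_1,\dots,s_n\mid x_0)=nh$. Therefore
\[I(x_0;\gamma_n)\leqslant\mathsf H(z_0,s_1,\dots,s_n)-nh\leqslant\log M+2an.\]
As $a$ is arbitrary, the lemma follows.
\hfill$\blacksquare$

\begin{proposition}[overlaps]\label{overlap}
Let $\mu_n\leqslant\pi_n$ be positive measures of mass at least $\beta>0$. Then for every $\eta>0$ and all large $n$,
\[\sum_\gamma\mu_n(\gamma)\,\omega(\gamma)\geqslant\tfrac12\beta e^{-\eta n}.\]
\end{proposition}

{\it Proof.}
Let $\mathcal G_n$ be the event that both $p_n(x_0,\gamma_n)$ and $p_n(x_n,\gamma_n^{-1})$ are at most $e^{\eta n}\pi_n(\gamma_n)$. By reversibility, $(x_n,\gamma_n^{-1})$ has the same law as $(x_0,\gamma_n)$. So Lemma \ref{info} gives $\Pb(\mathcal G_n)\to1$.

For $\gamma$ with $\pi_n(\gamma)>0$, consider the measure
\[\chi_\gamma(A)=\Pb(x_0\in A,\ \mathcal G_n\mid\gamma_n=\gamma).\]
It is carried by $S_\gamma$. The first condition in $\mathcal G_n$ gives $\chi_\gamma\leqslant e^{\eta n}\nu_X$. The second, together with reversibility, gives $\gamma_*\chi_\gamma\leqslant e^{\eta n}\nu_X$. Thus $\chi_\gamma\leqslant e^{\eta n}\tau_\gamma$, and
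\[\omega(\gamma)\geqslant e^{-\eta n}\,\Pb(\mathcal G_n\mid\gamma_n=\gamma).\]
Since $\mu_n\leqslant\pi_n$, the sum in the statement is at least $e^{-\eta n}\big(\beta-\Pb(\mathcal G_n^c)\big)$.
\hfill$\blacksquare$

\subsection{Oscillating functions}

\begin{lemma}\label{test}
Let $Z\supset X$ be an $S$-invariant set. Assume that one of the following holds:
\begin{enumerate}
\item[(a)] $m(Z)=0$.
\item[(b)] $\nu$ is absolutely continuous on $Z$, and there is an almost invariant sequence $A_j\subset Z$ such that $\one_{A_j}$ converges weak$^*$ in $L^\infty(Z,\nu)$ to a constant $t\in(0,1)$.
\end{enumerate}

Then there is a weakly null sequence of non-negative unit vectors $f_j\in L^2(G,m)$, supported in a fixed compact set, such that
\[\liminf_j\langle\delta_\gamma*f_j,f_j\rangle\geqslant\omega(\gamma)\qquad\text{for every }\gamma\in\Gamma.\]
\end{lemma}

{\it Proof.}
We use repeatedly that, for a probability density $\varphi$,
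\begin{equation}\label{hell}
\langle\delta_\gamma*\sqrt\varphi,\sqrt\varphi\rangle\geqslant\int\min\big(\varphi(x),\varphi(\gamma x)\big)\,dm(x).
\end{equation}

(a) Let $U_j$ be compact neighborhoods decreasing to $\{1\}$, and let $u_j$ be the normalized Haar measure on $U_j$. Let $\varphi_j$ be the density of $\nu_X*u_j$, and put $f_j=\sqrt{\varphi_j}$. Right convolution commutes with left translation. So $\tau_\gamma*u_j$ lies below both $\nu_X*u_j$ and $\gamma^{-1}_*(\nu_X*u_j)$, and \eqref{hell} gives $\langle\delta_\gamma*f_j,f_j\rangle\geqslant\omega(\gamma)$.

Given $a>0$, choose a compact set $K_0\subset X$ with $\nu_X(K_0)>1-a$. Then $m(K_0U_j)\to0$, while $f_j^2$ has mass at most $a$ outside $K_0U_j$. Hence $f_j\to0$ weakly.

(b) Fix $r\geqslant1$, and consider $A=A_{j_1}\cap\dots\cap A_{j_r}$. Let $j_r\to\infty$, then $j_{r-1}\to\infty$, and so on. In this iterated limit,
\[\nu_X(A)\to t^r,\qquad\tau_\gamma(A)\to t^r\omega(\gamma),\qquad\tau_\gamma(A\setminus\gamma^{-1}A)\to0.\]
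The last limit holds by almost invariance, because $\tau_\gamma$ is carried by $S_\gamma$. By a diagonal choice, we obtain sets $A^{(r)}$ with $0<\nu_X(A^{(r)})\to0$ and
\[\frac{\tau_\gamma(A^{(r)}\cap\gamma^{-1}A^{(r)})}{\nu_X(A^{(r)})}\to\omega(\gamma)\qquad\text{for every }\gamma.\]

Let $f_r^2$ be the density of the normalized restriction of $\nu_X$ to $A^{(r)}$. By \eqref{hell}, $\langle\delta_\gamma*f_r,f_r\rangle$ is at least the last ratio. Finally, let $\varphi=d\nu_X/dm$. For $f\in L^2(G)$, the number $|\langle f_r,f\rangle|^2$ is at most the integral of $|f|^2$ over $A^{(r)}\cap\{\varphi>0\}$. This tends to $0$, because $\nu_X(A^{(r)})\to0$.
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{general}}
It remains to prove assertion (3).

{\bf Claim.} No $S$-invariant set $Z\subset\Omega_2$ of positive measure satisfies (a) or (b) of Lemma \ref{test}.

{\it Proof of the claim.}
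Suppose that $Z$ does. Take $X$, $F$, $\beta$, $\kappa$ and $\mu_n$ from Proposition \ref{escape}, and take $f_j$ from Lemma \ref{test}. Let $K$ be a compact set containing $XX^{-1}$ and the supports of all the $f_j$. Let $c>0$ be given by Proposition \ref{gap}. Applying Proposition \ref{overlap} with $\eta=c/2$, we get for every large $n$
\[\tfrac12\beta e^{-cn/2}\leqslant\sum_\gamma\mu_n(\gamma)\,\omega(\gamma)\leqslant\liminf_j\langle\mu_n*f_j,f_j\rangle\leqslant e^{-cn}.\]
This is impossible when $n$ is large.
\hfill$\square$

If $\nu$ were not absolutely continuous on $\Omega_2$, it would charge an $m$-null subset of $\Omega_2$. The $S$-saturation of that set would satisfy (a). So $\nu$ is absolutely continuous on $\Omega_2$.

Next, consider the measure algebra of invariant subsets of $\Omega_2$. Suppose that it had a diffuse part $Z$. A sequence of independent invariant subsets of $Z$, each of relative measure $\frac12$, would then satisfy (b) with $t=\frac12$. So this algebra is atomic.

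Finally, let $Z$ be an atom. If $S$ were not strongly ergodic on $Z$, there would be an almost invariant sequence whose relative measures converge to some $t\in(0,1)$. Any weak$^*$ limit of its indicator functions is invariant, hence equal to $t$. So (b) would hold, which contradicts the claim.
\hfill$\blacksquare$

\section{Proofs of Corollaries \ref{solid}, \ref{homog}, \ref{furst} and \ref{oe}}

\subsection{Proof of Corollary \ref{solid}}
By Theorem \ref{general}(2) and the hypothesis, $S$ is hyperfinite on $\{N=B\}$ for every $B\neq\R1,\cA$. Hence it is hyperfinite on $\Omega_0\cup\Omega_1$. We take this set, together with an invariant null set, as $Z_0$. The other sets are given by Theorem \ref{general}(3).
\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{homog}}
Choose a Borel section $\iota:G/H\to G$, and write $\gamma\iota(z)=\iota(\gamma z)c(\gamma,z)$ with $c(\gamma,z)\in H$. Let $\tilde\nu$ be the law of $\iota(z)h$, where $z$ has law $\nu$ and $h$ is independent of $z$, with law equivalent to the Haar measure of $H$. The class of $\tilde\nu$ is invariant under left translation by $\Gamma$ and right translation by $H$.

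{\bf Claim.} If $R_\Gamma$ is $\tilde\nu$-hyperfinite, then $\Gamma\curvearrowright(G/H,\nu)$ is amenable.

{\it Proof of the claim.}
We use Reiter's criterion. There are Borel maps $u_k:G\to\Prob(\Gamma)$ such that $\|\gamma u_k(x)-u_k(\gamma x)\|_1\to0$ in measure, for each $\gamma$. Given a probability density $\psi$ for the left Haar measure of $H$, put $v_k(z)=\int_Hu_k(\iota(z)h)\psi(h)\,dh$. Then
\[\limsup_k\int\|\gamma v_k(z)-v_k(\gamma z)\|_1\,d\nu(z)\leqslant\int\|\psi(c(\gamma,z)^{-1}\,\cdot\,)-\psi\|_1\,d\nu(z).\]
Since $H$ is amenable, a suitable $\psi$ makes the right side arbitrarily small for any finite set of elements $\gamma$.
\hfill$\square$

The last assertion of the corollary follows from the claim and Corollary \ref{solid}, since $\tilde\nu$ is singular when $\nu$ is.

In general, apply Theorem \ref{general} to $(R_\Gamma,\tilde\nu)$. Right translation by $h\in H$ preserves each relation $R_{\Gamma_B}$ and the class of $\tilde\nu$. So it preserves each $D_B$ up to a null set, and $N(xh)=N(x)$ almost everywhere. By Fubini's theorem, $N$ descends to an equivariant map $G/H\to\fB$. By ergodicity, this map takes values in a single $\Gamma$-orbit.

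If that orbit is $\{\R1\}$, the claim applies. If it is $\{\cA\}$, then $\tilde\nu$, and hence $\nu$, is absolutely continuous. Otherwise the orbit is $\Gamma/(\Gamma\cap L_B)$, where $L_B$ is a proper algebraic subgroup.
\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{furst}}
The group $P$ is amenable, and $\hat\nu$ is ergodic because the stationary measure is unique. Suppose that there is an equivariant map $G/P\to\Gamma/(\Gamma\cap L)$, with $L$ a proper algebraic subgroup. The image of $\nu$ is then a stationary probability measure on a countable transitive $\Gamma$-set. Its atoms of maximal mass form a finite invariant set. So $\Gamma\cap L$ has finite index in $\Gamma$, contradicting Zariski density. The dichotomy now follows from Corollary \ref{homog}.

If $\Gamma$ is dense and $\nu$ is absolutely continuous, then $\hat\nu$ is equivalent to Lebesgue measure, because $\Gamma$ acts ergodically on the latter. This action is not amenable, by \cite{BrG07}.

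Finally, assume that the action is amenable, and let $(Z,\zeta)$ be a boundary as in the statement. By \cite{Zi78}, there is an equivariant measurable map $\psi:G/P\to\Prob(Z)$. The measure $\int\psi\,d\nu$ is stationary, so it equals $\zeta$.

Let $z_\infty\in G/P$ be the limit point of the random walk. Its conditional law given $g_1,\dots,g_n$ is $g_1\cdots g_n\nu$. By martingale convergence,
\[g_1\cdots g_n\zeta=\E[\psi(z_\infty)\mid g_1,\dots,g_n]\to\psi(z_\infty)\qquad\text{almost surely}.\]
Since $(Z,\zeta)$ is a boundary, this limit is a Dirac mass. So $\psi$ defines the required quotient map.
\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{oe}}
By Theorem \ref{main}, $\nu\ll m$ and $S$ is strongly ergodic. From here we follow the method of \cite{Io17}. Let $Z$ be a conull subset of the domain of $\theta$ on which $\nu$ is equivalent to $m$. For $t\in G$ and $x\in Z\cap Zt^{-1}$, put
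\[\rho_t(x)=\theta(x)^{-1}\theta(xt).\]
Since $\nu\ll m$, right translation is continuous in measure. In particular, $\nu(Z\cap Zt^{-1})\to1$ and $\rho_t\to1$ in measure, as $t\to1$.

For $\gamma\in\Gamma$, the function $w_\gamma(x)=\theta(\gamma x)\theta(x)^{-1}$ on $S_\gamma\cap Z\cap\gamma^{-1}Z$ takes values in the countable group $\Lambda$. So, outside a subset of $S_\gamma$ whose measure tends to $0$ as $t\to1$, we have $w_\gamma(xt)=w_\gamma(x)$, and hence $\rho_t(\gamma x)=\rho_t(x)$.

It follows that for all $t$ near $1$, the map $\rho_t$ equals a constant $\delta(t)$ on a set of measure greater than $\frac9{10}$. Otherwise, suitable preimages under maps $\rho_{t_j}$, with $t_j\to1$, would form an almost invariant sequence with measures bounded away from $0$ and $1$.

The identity $\rho_{st}(x)=\rho_s(x)\rho_t(xs)$ gives $\delta(st)=\delta(s)\delta(t)$ for $s,t$ near $1$. The map $\delta$ is continuous at $1$, and $\delta(t)\neq1$ for $t\neq1$ because $\theta$ is injective. So $\delta$ induces an automorphism of $\mathfrak g$, and it extends to an automorphism of $G=\Ad(G)$.

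By Fubini's theorem, there is $x_0\in Z$ such that $x_0t\in Z$ and $\theta(x_0t)=\theta(x_0)\delta(t)$ for a set of $t$ of positive Haar measure. Put $b=\theta(x_0)\delta(x_0)^{-1}$ and $\alpha(x)=b\delta(x)b^{-1}$. Then $\theta(x)=\alpha(x)b$ on a set $V\subset Z$ of positive measure.

If $x,\gamma x\in V$ are $S$-equivalent, then $\alpha(\gamma)=\theta(\gamma x)\theta(x)^{-1}\in\Lambda$. So the restriction of $S$ to $V$ is contained in $R_\Delta$, where $\Delta=\Gamma\cap\alpha^{-1}(\Lambda)$. This restriction is ergodic, so almost all of $V$ lies in a single coset of $\overline\Delta$. As $m(V)>0$, we conclude that $\overline\Delta=G$.
\hfill$\blacksquare$

\end{document}
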